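\documentclass{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diag}{Diag}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
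\newtheorem{rmk}[theo]{Remark}
\newtheorem{assumpt}[theo]{Assumption}
\numberwithin{equation}{section}

\title{Local Minimizers in Smoothed Quasi-Polynomial Time for\\ Equality Constrained Optimization over a Convex Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimization of a smooth nonconvex function over $\{x\in\X: c(x)=0\}$, where $\X$ is described by scalar or semidefinite inequalities and the constraints are nondegenerate. The usual complexity bounds provide an $\eps$-stationary point at a cost that is a power of $1/\eps$, and finding a true local minimizer is NP-hard. We prove that the picture changes after a small Gaussian linear perturbation of the objective. For every instance, with high probability, our algorithm locates a strict local minimizer of the perturbed problem that satisfies strict complementarity and the second-order sufficient condition (SOSC). Accuracy $\eps$ then costs only $O(\log\log(1/\eps))$ Newton steps. The cost of locating the minimizer is quasi-polynomial in the dimension, the problem constants and the inverse noise level. It is polynomial for any number of equalities together with polylogarithmically many scalar inequalities. The algorithm takes constraint dissolving steps while the linear term follows a random path that ends at the given instance. The same idea finds exact local optima of combinatorial problems, including local max-cut on arbitrary graphs, in smoothed polynomial time.
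\end{abstract}

\section{Introduction}

The subject of this paper is the family of problems
\begin{equation}\label{NCP}\tag{NCP$_v$}
\begin{aligned}
\min_{x\in\R^n}\quad & f_v(x):=f(x)-\inner{v,x}\\
\text{s.\,t.}\quad & c(x)=0,\qquad x\in\X:=\{x\in\R^n: G(x)\succeq 0\},
\end{aligned}
\end{equation}
indexed by $v\in\R^n$. Here $c:\R^n\to\R^p$, and $G$ takes values in the space $\Sy$ of symmetric $m\times m$ matrices with a fixed block-diagonal pattern. Blocks of size one are ordinary inequalities, and $p=0$ or $m=0$ is allowed. Affine mappings $G$ already describe boxes, balls, simplices, second-order cones and the positive semidefinite cone. Our proofs do not use the convexity of $\X$. We write $\K$ for the feasible set and collect all constants of the problem in one integer $P\ge4$.

\begin{assumpt}\label{As}
\begin{enumerate}
\item We have $n,p,m\le P$. The set $\K$ is compact and lies in the ball of radius $P$ about the origin. A point $x^\circ\in\K$ is given.
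\item On $\{x:\dist(x,\K)<1/P\}$, the mappings $f,c,G$ and their first and second derivatives are bounded by $P$ and are $P$-Lipschitz.
\item For all $x\in\K$, $\lambda\in\R^p$ and $S\in\Sy$,
\begin{equation}\label{eq:nd}
\norm{\nabla c(x)\lambda-DG(x)^*S}^2+\tr\big(SG(x)S\big)\ \ge\ P^{-2}\big(\norm{\lambda}^2+\norm{S}^2\big).
\end{equation}
\end{enumerate}
\end{assumpt}

Condition \eqref{eq:nd} is constraint nondegeneracy with an explicit constant (Section~\ref{sec:cq}). Nothing is assumed about the stationary points of $f$.

For $Y\in\Sy$ and $\theta>0$, let $k_l$ be the number of eigenvalues of the $l$-th block of $Y$ in $[-\theta,\theta]$, and put
\[
d(Y,\theta):=\sum_l k_l(k_l+1)/2 .
\]
We fix an integer $\bar d\le m^2$ with $d(G(x),1/P)\le\bar d$ for all $x\in\K$. For scalar inequalities, $\bar d$ bounds the number of constraints that can be nearly active at the same point.

\subsection{Complexity of existing approaches}

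Xiao, Tang, Wang and Toh \cite{XTWT}, extending \cite{XLT}, dissolve the equality constraints into a smooth exact penalty over a convex set. Their reformulation preserves stationary points, strict complementarity and SOSC points. It yields an $O(\eps^{-2})$ bound for first-order stationarity, and it gives access to fast local methods near SOSC points. Further developments include \cite{HLTX,JLSS}. These results leave a basic question open: \emph{how long does it take to reach a point from which a fast local method converges to a true local minimizer?}

Other complexity bounds do not answer it. Recent penalty methods \cite{GG,ZLLX} find approximate KKT points, and the methods of \cite{GEB,HL,SZHLY} find approximate second-order points, in a number of steps that is a power of $1/\eps$. Such points need not be near any local minimizer. Local linear rates, as in \cite{CGR}, apply only after a suitable neighborhood has been reached.

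In the worst case the question has a negative answer. For quadratic programs it is NP-hard to check local optimality \cite{MK}, and also to get close to a local minimizer \cite{AZ}. Computing a KKT point of a box-constrained quadratic program is CLS-complete \cite{FGHS}. Finding stationary points to high accuracy is PLS-complete even without constraints \cite{HZ}.

For almost every perturbation, on the other hand, local minimizers satisfy strict complementarity and SOSC \cite{SR,DIL}, and proximal methods asymptotically avoid the remaining critical points of semialgebraic weakly convex problems \cite{DD}. These statements are qualitative. Good quantitative bounds cannot hold for all minimizers at once, because exponentially ill-conditioned ones may survive every small perturbation (Remark~\ref{rmk:bad}). An algorithm has to avoid them.

Smoothed analysis \cite{ST} is the natural way to ask whether this is possible. An adversary chooses the instance, the instance is perturbed at random, and the perturbed instance must be solved. The smoothed bounds known to us for nonconvex continuous problems rely on special structure, such as low rank \cite{KN} or an underlying convex program \cite{CM}.

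\subsection{Constraint dissolving along a random path}

We let $v$ be Gaussian. It is part of the input, so the algorithm cannot choose it. The algorithm draws a stationary Ornstein--Uhlenbeck sequence $v_0,v_1,\dots$ that passes through $v$ at a random time. At time $t$ it takes a descent step for $f_{v_t}$, corrects it with a constraint dissolving mapping, and moves to the best point seen so far.

The analysis has two parts. First, the increments of $v_t$ have almost no drift, so the total progress of the algorithm is bounded. Two distant points with nearly equal values would produce much progress under the next increment. Hence the iterates move no faster than a polynomial multiple of the path (Proposition~\ref{prop:stab}). Second, iterates that move so slowly cannot keep many constraints close to violating strict complementarity. The dimension of the nearly degenerate part at least halves from one time scale to the next (Proposition~\ref{prop:decay}). After logarithmically many scales none of it is left.

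Several ingredients have precedents. Following a perturbed leader comes from online learning \cite{KV}, where random-walk perturbations are known to cause few changes of leader \cite{DLN}. Random objectives isolate global optima of discrete problems \cite{BV}. These works use global optimization, whereas our leader is chosen from an adaptively generated list. Homotopies through Gaussian instances are central to the smoothed analysis of polynomial systems \cite{BC}. Balancing a union bound against the number of near-ties recalls the analysis of local max-cut in \cite{ER}. We also use squared slack variables \cite{LFF,DW} and Kojima's form of the KKT system \cite{Koj}.

\subsection{Contributions}

An \emph{operation} is an arithmetic operation or comparison on real numbers, a square root or exponential, a symmetric eigendecomposition of order polynomial in $P$, a uniform or Gaussian sample, or an evaluation of $f,c,G$ and their first two derivatives.

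\begin{theo}\label{thm:main}
There is an absolute constant $C_\star$ with the following property. Suppose Assumption~\ref{As} holds, $1/P\le\sigma\le P$, and $v\sim\mathcal N(0,\sigma^2I_n)$. Put $b=\log_2P$ if all blocks of $G$ have size one, and $b=2$ otherwise. Let $L\ge0$ be the least integer with $b^L>\bar d$, and let
\[
N:=P^{C_\star(L+1)}.
\]
Algorithm~\ref{alg} stops after at most $N$ operations. With probability at least $1-1/P$ over $v$ and the samples drawn by the algorithm, \eqref{NCP} has a KKT triple $(x^*,\lambda^*,S^*)$ such that:
\begin{enumerate}
\item $x^*$ is a strict local minimizer, and $f_v(x^*)\le f_v(x^\circ)+1/P$;
\item strict complementarity holds with $G(x^*)+S^*\succeq N^{-1}I_m$, and SOSC holds with modulus $P^{-C_\star}$;
\item Newton's method for the KKT equation \eqref{eq:kkt}, started at the output, is within $2^{-2^k}$ of $(x^*,\lambda^*,G(x^*)-S^*)$ after $k$ steps.
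\end{enumerate}
\end{theo}

A smaller failure probability is obtained by enlarging $P$. The bound takes the following forms.
\begin{center}
\begin{tabular}{l|l}
\hline
Constraints in addition to $c(x)=0$ & $N$\\ \hline
None, or $\bar d=O(1)$ & $P^{O(1)}$\\
Scalar inequalities with $\bar d\le(\log P)^{O(1)}$ & $P^{O(1)}$\\
Any $m$ scalar inequalities & $P^{O(1+\log m/\log\log P)}$\\
Semidefinite constraints of total order $m$ & $P^{O(1+\log m)}$\\ \hline
\end{tabular}
\end{center}

We know of no earlier smoothed bound that is subexponential in both $n$ and $\log(1/\eps)$, even for general smooth functions on a sphere or general quadratics on a box. For discrete feasible sets, the first part of the analysis already gives a polynomial bound (Theorem~\ref{thm:disc}).

The general bound is quasi-polynomial, and we do not prove that it can be made polynomial. The constant $C_\star$ is large, so the result concerns complexity and we report no experiments.

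\subsection{Organization}

Section 2 sets up the KKT system and the consequences of nondegeneracy. Section 3 proves the three main estimates. Section 4 states the algorithm, proves Theorem~\ref{thm:main} and treats particular feasible sets. Section 5 lists open questions.

\section{Preliminaries}

\subsection{Notation}

Vectors carry the Euclidean norm, matrix variables the Frobenius norm, and linear mappings the operator norm. The transposed Jacobian of $c$ is $\nabla c$, and $DG(x)^*$ is the adjoint of the derivative of $G$.

The letter $C$ denotes absolute constants that may change from line to line. We write $\alpha\lesssim\beta$, or $\alpha=O_P(\beta)$, if $\norm{\alpha}\le P^C\beta$. A number is \emph{small} if it is at most $P^{-C}$ for a sufficiently large absolute constant $C$. Numerical factors and powers of $n,p,m$ are absorbed by this notation.

For $Y\in\Sy$, let $Y_+$ be its projection onto the positive semidefinite cone, $Y_-:=Y_+-Y$ and $|Y|:=Y_++Y_-$. All three mappings are nonexpansive. For an index set $J$, let $\Sy_J$ be the subspace of matrices in $\Sy$ supported on $J\times J$, and let $H_J$ be the projection of $H$ onto it. Let $\mathcal B$ be the space of all square matrices with the block pattern of $\Sy$. Conjugating $G$ by an orthogonal matrix in $\mathcal B$ preserves Assumption~\ref{As}, so any one given element of $\Sy$ may be taken diagonal.

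\subsection{Stationarity}

For $w=(x,\lambda,Y)\in\R^n\times\R^p\times\Sy$, define
\[
\Phi(w):=\big(\nabla f(x)+\nabla c(x)\lambda-DG(x)^*Y_-,\ \ c(x),\ \ G(x)-Y_+\big).
\]
The KKT triples $(x,\lambda,S)$ of \eqref{NCP} correspond, through $Y=G(x)-S$ and $S=Y_-$, to the solutions of
\begin{equation}\label{eq:kkt}
\Phi(w)=(v,0,0).
\end{equation}
Strict complementarity means that $Y$ is nonsingular.

\begin{defin}
We call $w$ an $\eps$-point for $v$ if $\norm{w}\le P^7$, $\dist(x,\K)\le\eps$ and $\norm{\Phi(w)-(v,0,0)}\le\eps$.
\end{defin}

Let $W(x,\lambda,S)$ be the Hessian in $x$ of $f+\inner{\lambda,c}-\inner{S,G}$. For nonsingular $Y$, write $E_u:=DG(x)u$ and set
\[
\T_w:=\{u:\nabla c(x)^\top u=0,\ Y_-E_uY_-=0\},\qquad
\Q_w(u):=\inner{u,W(x,\lambda,Y_-)u}+2\tr\big(Y_-E_uY_+^\dagger E_u\big).
\]
At a strictly complementary solution, $\T_w$ is the critical cone and the last term of $\Q_w$ is the curvature term of the semidefinite cone. We say that \emph{SOSC holds with modulus $\mu>0$} if $\Q_w(u)\ge\mu\norm{u}^2$ on $\T_w$. In that case $x$ is a strict local minimizer \cite{Sha}, \cite[Section 5.3]{BS}. Since $\T_w$ is a subspace, SOSC and strong SOSC coincide.

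The next lemma confines the nonsmoothness of $\Phi$ to the small eigenvalues of $Y$.

\begin{lem}\label{lem:proj}
Let $Y^0=\Diag(y)$, $\theta>0$ and $J=\{i:|y_i|\le\theta\}$. Define $\J:\Sy\to\Sy$ by
\[
(\J H)_{ij}=\frac{(y_i)_++(y_j)_+}{|y_i|+|y_j|}H_{ij}\ \text{ if }(i,j)\notin J\times J,\qquad (\J H)_{ij}=0\ \text{ otherwise.}
\]
\begin{enumerate}
\item At a nonsingular $Y$, the derivative $\D_Y$ of $Y\mapsto Y_+$ satisfies
$\norm{\D_YH-\J H}\le\norm{H_J}+4\theta^{-1}\norm{Y-Y^0}\norm{H}$.
\item If $Y,Y'$ are within $r$ of $Y^0$ and $H=Y-Y'$, then
$\norm{Y_+-Y'_+-\J H}\le\norm{H_J}+8r^2/\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
The mapping $Y\mapsto Y_+$ is smooth at nonsingular matrices. It is nonexpansive and is the gradient of $\frac12\norm{Y_+}^2$, so $\D_Y$ is self-adjoint with norm at most one. Differentiating $Y_+Y_-+Y_-Y_+=0$ gives
\[
|Y|(\D_YH)+(\D_YH)|Y|=Y_+H+HY_+ .
\]
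Replacing $|Y|$ and $Y_+$ by $|Y^0|$ and $Y^0_+$ causes an error of at most $4\norm{Y-Y^0}\norm{H}$. Outside $J\times J$ we have $|y_i|+|y_j|>\theta$. So, with $\Pi$ the projection onto $\Sy_J^\perp$,
\[
\norm{\Pi\D_Y-\J}\le4\theta^{-1}\norm{Y-Y^0}.
\]
The adjoint $\D_Y\Pi-\J$ obeys the same bound, and (1) follows from $H=H_J+\Pi H$.

If $Y$ is nonsingular, the segment from $Y'$ to $Y$ contains only finitely many singular matrices. Integrating (1) along it gives (2). The general case follows by continuity.
\end{proof}

For nonsingular $Y$ we obtain
\begin{equation}\label{eq:jac}
\Phi'(w)(u,\eta,H)=\big(Wu+\nabla c\,\eta+DG^*(H-\D_YH),\ \ \nabla c^\top u,\ \ E_u-\D_YH\big),
\end{equation}
where $W=W(x,\lambda,Y_-)$. When $J=\emptyset$, Lemma~\ref{lem:proj}(1) gives $\D_{Y^0}=\J$ and
\begin{equation}\label{eq:lip}
\norm{\D_Y-\D_{Y^0}}\le4\theta^{-1}\norm{Y-Y^0}.
\end{equation}

\begin{lem}\label{lem:inertia}
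Let $\mathcal W$ be a connected set on which $Y$ is nonsingular and $\norm{\Phi'(w)^{-1}}\le\beta$. Suppose that at one point of $\mathcal W$ all eigenvalues of $\Q_w$ on $\T_w$ exceed $-1/\beta$. Then $\Q_w(u)\ge\norm{u}^2/\beta$ for all $w\in\mathcal W$ and $u\in\T_w$.
\end{lem}
\begin{proof}
Fix $w\in\mathcal W$, take $Y=\Diag(y)$, and let $\alpha$ and $\gamma$ index its positive and negative entries. The range of $(\eta,H)\mapsto\nabla c\,\eta+DG^*H$ on $\R^p\times\Sy_\gamma$ is $\T_w^\perp$. This mapping is injective, because a vector in its kernel gives a vector $(0,\eta,H)$ in the kernel of \eqref{eq:jac}. Hence $\T_w$, and the eigenvalues of $\Q_w$ on it, depend continuously on $w$.

Let $u\in\T_w$ be an eigenvector with eigenvalue $\mu$. The $\gamma\times\gamma$ block of $E_u$ vanishes, so $\D_YH=E_u$ has a solution, in which $H_\gamma$ is free. For $u'\in\T_w$, the inner product of $u'$ with the first component of \eqref{eq:jac} is
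\[
\inner{u',Wu}+2\sum_{i\in\alpha,\,j\in\gamma}\frac{|y_j|}{y_i}(E_u)_{ij}(E_{u'})_{ij}=\mu\inner{u',u}.
\]
We can therefore choose $\eta$ and $H_\gamma$ so that $\Phi'(w)(u,\eta,H)=(\mu u,0,0)$. Thus $|\mu|\ge1/\beta$. All eigenvalues are then positive at the given point, and by continuity they are positive throughout $\mathcal W$.
\end{proof}

We use the Newton--Kantorovich theorem in the following form.

\begin{lem}[{\cite[12.6.2]{OR}}]\label{lem:kant}
Let $\Phi'$ be $\Lambda$-Lipschitz on the ball of radius $\rho$ about $w^0$. Suppose $\norm{\Phi'(w^0)^{-1}}\le\beta$, $\norm{\Phi(w^0)-g}\le\eps$, $\beta^2\Lambda\eps\le1/4$ and $2\beta\eps<\rho$. Then the Newton iterates $w^k$ for $\Phi(w)=g$ converge to a solution $w^*$, and $\norm{w^k-w^*}\le4\beta\eps\,2^{-2^k}$.
\end{lem}

\subsection{Comments on nondegeneracy and genericity}\label{sec:cq}

The left side of \eqref{eq:nd} vanishes exactly when $\nabla c(x)\lambda=DG(x)^*S$ and $G(x)S=0$. By compactness, \eqref{eq:nd} holds for some $P$ if and only if every feasible point is nondegenerate. For scalar constraints this is the linear independence constraint qualification. Nondegeneracy is also the case $r=p$ of \cite[Assumption 1.1]{XTWT}, under which that paper constructs its dissolving mappings for nonlinear constraints. We need the following consequence.

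\begin{lem}\label{lem:mult}
Let $\eps$ be small and let $w$ be an $\eps$-point for $v$. Then
\begin{equation}\label{eq:nd2}
\norm{(\eta,H)}\lesssim\norm{\nabla c(x)\eta-DG(x)^*H}+\norm{Y_+H}\qquad\text{for all }(\eta,H)\in\R^p\times\Sy.
\end{equation}
If $w'$ is an $\eps$-point for $v'$, then $\norm{w-w'}\lesssim\norm{x-x'}+\norm{v-v'}+\eps$.
\end{lem}
\begin{proof}
Take $\bar x\in\K$ within $\eps$ of $x$, and let $q=\norm{\nabla c(\bar x)\eta-DG(\bar x)^*H}$. We have $q^2\lesssim q\norm{(\eta,H)}$ and $\tr(HG(\bar x)H)\le\norm{H}\norm{G(\bar x)H}$. So \eqref{eq:nd} gives $\norm{(\eta,H)}\lesssim q+\norm{G(\bar x)H}$. Replacing $\bar x$ by $x$ and $G(\bar x)$ by $Y_+$ changes the right side by $O_P(\eps\norm{(\eta,H)})$, which can be absorbed. This proves \eqref{eq:nd2}.

Now let $h=\norm{x-x'}+\norm{v-v'}+\eps$, $\eta=\lambda-\lambda'$ and $H=Y_--Y'_-$. The third component of $\Phi$ gives $\norm{Y_+-Y'_+}\lesssim h$. The first gives $\norm{\nabla c(x)\eta-DG(x)^*H}\lesssim h$. Also $Y_+H=(Y'_+-Y_+)Y'_-=O_P(h)$. Apply \eqref{eq:nd2}.
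\end{proof}

\begin{rmk}\label{rmk:bad}
On $[0,1]\times[-1,1]^k$ with $k\ge2$, let $f(x)=x_0\sum_{i=1}^k2^{-i}x_i-\sum_{i=1}^kx_i^2$, and let $\norm{v}_\infty\le1/2$. A vertex with $x_0=0$ is a strict local minimizer of $f_v$ whenever the multiplier $\sum_{i=1}^k2^{-i}x_i-v_0$ is positive. For every such $v$, some choice of signs puts this multiplier in $(0,2^{1-k}]$. So Theorem~\ref{thm:main}(2) fails for some local minimizers, and it has to be proved for the one that the algorithm selects.
\end{rmk}

\section{Stability and conditioning}

\subsection{Basic properties of the constraint dissolving step}\label{sec:step}

For $z=(x,Z)\in\R^n\times\mathcal B$, put $\tilde c(z):=(c(x),ZZ^\top-G(x))$ and $\M:=\tilde c^{-1}(0)$. We write $f_v(z)$ for $f_v(x)$. Since
\[
\nabla\tilde c(z)(\lambda,S)=\big(\nabla c(x)\lambda-DG(x)^*S,\ 2SZ\big),
\]
condition \eqref{eq:nd} shows that the least singular value of $\nabla\tilde c$ is at least $1/P$ on $\M$. It is at least $1/(2P)$ at a small distance from $\M$. There we use the constraint dissolving mapping
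\[
\A(z):=z-\nabla\tilde c(z)\big(\nabla\tilde c(z)^\top\nabla\tilde c(z)\big)^{-1}\tilde c(z)
\]
of the type introduced in \cite{XLT}. If $\dist(z,\M)$ is small, then
\begin{equation}\label{eq:A}
\norm{\A(z)-z}\lesssim\norm{\tilde c(z)},\qquad\norm{\tilde c(\A(z))}\lesssim\norm{\tilde c(z)}^2,\qquad\dist(z,\M)\lesssim\norm{\tilde c(z)}.
\end{equation}
The first bound is immediate, the second is Taylor's formula, and the third follows by iterating $\A$.

Fix a small step size $a>0$, and let $\Omega:=\{z:\dist(z,\M)\le a^3\}$. Given $z\in\Omega$ and $v$, let $(\lambda,S)$ minimize $\norm{\nabla f_v(z)+\nabla\tilde c(z)(\lambda,S)}$, and put
\[
\ell:=f_v+\inner{(\lambda,S),\tilde c},\qquad w(z,v):=(x,\lambda,G(x)-S).
\]
The vector $\nabla\ell(z)$ lies in $\ker\nabla\tilde c(z)^\top$. Let $\xi_1=-\nabla\ell(z)/\norm{\nabla\ell(z)}$, and let $\xi_2$ minimize $\nabla^2\ell(z)[\xi,\xi]$ over the unit vectors of this kernel. A direction that is undefined is set to zero. The \emph{candidates} at $(z,v)$ are $\A(z+a\xi_1)$ and $\A(z\pm a\xi_2)$.

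\begin{prop}\label{prop:step}
The candidates belong to $\Omega$. Suppose that $\norm{v}\le P^4$ and that no candidate has $f_v$-value below $f_v(z)-a^3$. Then $w=w(z,v)=(x,\lambda,Y)$ is an $a^{1/3}$-point for $v$. If also $d(Y,\theta)=0$ for some $\theta\in(0,1]$, then
\[
\Q_w(u)\ge-P^Ca^{1/4}\theta^{-1}\norm{u}^2\qquad\text{for all }u\in\T_w.
\]
\end{prop}
\begin{proof}
Let $z'=\A(z+a\xi)$ be a candidate. As $\norm{\tilde c(z+a\xi)}\lesssim a^2$, \eqref{eq:A} gives $z'=z+a\xi+O_P(a^2)$ and $\dist(z',\M)\lesssim a^4$. Hence $z'\in\Omega$.

Assume now the two hypotheses. Then $\norm{(\lambda,S)}\le2P(P+P^4)\le P^6$, so $\norm{w}\le P^7$. On $\Omega$ we have $f_v=\ell+O_P(a^3)$. Therefore
\[
-a^3\le f_v(z')-f_v(z)=a\inner{\nabla\ell(z),\xi}+\tfrac12a^2\nabla^2\ell(z)[\xi,\xi]+O_P\big(a^2\norm{\nabla\ell(z)}+a^3\big).
\]
The choice $\xi_1$ gives $\norm{\nabla\ell(z)}\lesssim a$, and in particular $\norm{SZ}\lesssim a$. The choices $\pm\xi_2$ then give $\nabla^2\ell(z)[\xi_2,\xi_2]\ge-P^Ca$. Splitting an arbitrary $\xi=(u,U)$ into its components in and orthogonal to $\ker\nabla\tilde c(z)^\top$, we get
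\begin{equation}\label{eq:so}
\inner{u,W(x,\lambda,S)u}+2\inner{S,UU^\top}=\nabla^2\ell(z)[\xi,\xi]\ge-P^C\big(a\norm{\xi}^2+\norm{\xi}\norm{\nabla\tilde c(z)^\top\xi}\big),
\end{equation}
where $\nabla\tilde c(z)^\top\xi=(\nabla c(x)^\top u,\ ZU^\top+UZ^\top-E_u)$.

Let $-s<0$ be an eigenvalue of $S$, with a unit eigenvector $e$ supported in one block. Then $\norm{Z^\top e}\lesssim a/s$. This block of $Z$ is square, so the same block supports a unit vector $e'$ with $\norm{Ze'}\lesssim a/s$. Taking $\xi=(0,e(e')^\top)$ in \eqref{eq:so} gives $s\lesssim a+a/s$. Hence $\norm{S_-}\lesssim a^{1/2}$.

Put $R=ZZ^\top$ and $\hat Y=R-S_+$. Since $R-\hat Y_+=S_+-\hat Y_-$ and all four matrices are positive semidefinite,
\[
\norm{R-\hat Y_+}^2=\inner{R-\hat Y_+,S_+-\hat Y_-}\le\inner{R,S_+}\le\norm{Z}\norm{SZ}\lesssim a.
\]
Moreover $Y-\hat Y=G(x)-R+S_-=O_P(a^{1/2})$. Thus
\[
\norm{Y_+-R}\lesssim a^{1/2},\qquad\norm{Y_--S}=\norm{Y_+-G(x)}\lesssim a^{1/2}.
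\]
Together with $\norm{\nabla\ell(z)}\lesssim a$, this gives $\norm{\Phi(w)-(v,0,0)}\le P^Ca^{1/2}\le a^{1/3}$.

For the last assertion take $Y=\Diag(y)$ and $u\in\T_w$. Define $U\in\mathcal B$ by
\[
U_{ji}=\frac{(E_u)_{ji}}{2\sqrt{y_i}}\ \ (y_i,y_j>0),\qquad U_{ji}=\frac{(E_u)_{ji}}{\sqrt{y_i}}\ \ (y_i>0>y_j),\qquad U_{ji}=0\ \ (y_i<0).
\]
Then $Y_+^{1/2}U^\top+UY_+^{1/2}=E_u$, $\inner{Y_-,UU^\top}=\tr(Y_-E_uY_+^\dagger E_u)$ and $\norm{U}^2\lesssim\norm{u}^2/\theta$. Write $Z=R^{1/2}O$ with $O\in\mathcal B$ orthogonal. The matrix square root is $\frac12$-H\"older with constant one in the operator norm, so $\norm{R^{1/2}-Y_+^{1/2}}\lesssim a^{1/4}$. For $\xi=(u,UO)$ we therefore have $\norm{\nabla\tilde c(z)^\top\xi}\lesssim a^{1/4}\norm{\xi}$. The left side of \eqref{eq:so} equals $\Q_w(u)+O_P(a^{1/2}\norm{\xi}^2)$, and the assertion follows.
\end{proof}

\subsection{Stability of the leader}\label{sec:stab}

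In this subsection $\Omega$ is any measurable space, and $F:\Omega\to\R$ and $\psi:\Omega\to\R^n$ are bounded and measurable. Put
\[
F_v(z):=F(z)-\inner{v,\psi(z)},\qquad\Delta:=\sup|F|+\sigma\sqrt n\,\sup\norm{\psi}.
\]
For an integer $T\ge2$, let $(v_t)_{t\ge0}$ be the stationary sequence
\begin{equation}\label{eq:ou}
v_0\sim\mathcal N(0,\sigma^2I_n),\qquad v_{t+1}=e^{-1/T}v_t+\sigma\sqrt{1-e^{-2/T}}\;g_{t+1},
\end{equation}
where the $g_t$ are independent standard Gaussian vectors. Let $\F_t$ be generated by $v_0,\dots,v_t$. For $\tau=k/T$,
\begin{equation}\label{eq:cond}
v_{t+k}\mid\F_t\ \sim\ \mathcal N(e^{-\tau}v_t,\ s^2I_n),\qquad s^2=\sigma^2(1-e^{-2\tau}),
\end{equation}
and $s\ge\sigma\sqrt\tau$ if $\tau\le1/2$. For an adapted sequence $(z_t)$ in $\Omega$ and $t\le t'$, define the \emph{gain}
\[
\Gamma(t,t'):=F_{v_{t'}}(z_t)-F_{v_{t'}}(z_{t'}).
\]
We say that $(z_t)$ \emph{follows the leader} if all gains are nonnegative.

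\begin{prop}\label{prop:stab}
Let $t$ be uniform on $T$ consecutive nonnegative integers and independent of the sequence \eqref{eq:ou}. Let $1\le k\le T$ and $\tau=k/T$.
\begin{enumerate}
\item Every adapted sequence satisfies $\Ex\,\Gamma(t,t+k)\le3\Delta\tau$.
\item If the sequence follows the leader and $\tau\le1/2$, then $\Ex\norm{\psi(z_{t+k})-\psi(z_t)}\le12\Delta\sigma^{-1}\sqrt\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\bar F_j=\Ex F_{v_j}(z_j)$, so that $|\bar F_j|\le\Delta$. By \eqref{eq:cond}, for each fixed $j$,
\[
\Ex\,\Gamma(j,j+k)=\bar F_j-\bar F_{j+k}+(1-e^{-\tau})\,\Ex\inner{v_j,\psi(z_j)}\le\bar F_j-\bar F_{j+k}+\tau\Delta .
\]
Summing over $T$ consecutive values of $j$ leaves $2k$ of the terms $\pm\bar F_j$. This proves (1).

For (2), consider
\[
\Xi:=\Gamma(t+k,t+2k)-\Gamma(t,t+2k)=F(z_{t+k})-F(z_t)-\inner{v_{t+2k},\,\psi(z_{t+k})-\psi(z_t)}.
\]
Both gains are nonnegative, so (1) gives $\Ex|\Xi|\le9\Delta\tau$. Given $t$ and $\F_{t+k}$, the variable $\Xi$ is Gaussian with standard deviation at least $\sigma\sqrt\tau\,\norm{\psi(z_{t+k})-\psi(z_t)}$. The mean absolute value of a Gaussian variable is at least $\sqrt{2/\pi}$ times its standard deviation. Since $9\sqrt{\pi/2}<12$, (2) follows.
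\end{proof}

\subsection{Decay of the degenerate part}

We now compare an approximate KKT point with nearby approximate KKT points for a fresh Gaussian vector. The nearby point may depend on that vector in an arbitrary way.

\begin{prop}\label{prop:decay}
Let $\theta$ and $1/\kappa$ be small. Put $r=\theta/\kappa$ and $\theta'=\theta/\kappa^2$, and let $\eps\le\theta'$. Let $w^0$ be an $\eps$-point for $v^0$, and let $d=d(Y^0,\theta)$. Call $w$ a \emph{witness for $v$} if it is an $\eps$-point for $v$ and $\norm{w-w^0}\le r$. Let $v$ be Gaussian with any mean and covariance $s^2I_n$.
\begin{enumerate}
\item Every witness has $d(Y,\theta')\le d$. For $1\le j\le d$, the probability that $v$ has a witness with $d(Y,\theta')\ge j$ is at most $(P^Cr/s)^d\kappa^{-j}$.
\item If all blocks have size one, this probability is also at most $3^d\big(P^Cr/(\kappa s)\big)^j$.
\item Let $d=0$. Unless $\Phi'(w^0)$ has an inverse of norm at most $\kappa^2$, the probability that $v$ has a witness is at most $P^Cr/(\kappa s)$.
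\end{enumerate}
The constant $C$ does not depend on $\theta$, $\kappa$, $\eps$ or $s$.
\end{prop}
\begin{proof}
Take $Y^0=\Diag(y)$, and let $J$ and $\J$ be as in Lemma~\ref{lem:proj}. Then $|J|\le\dim\Sy_J=d$, and $r^2\le r^2/\theta=r/\kappa=\theta'$.

\emph{Step 1: an index set for each witness.}
Let $w$ be a witness. Let the columns of $V_0$ be orthonormal eigenvectors, each supported in one block, for the eigenvalues of $Y$ in $[-\theta',\theta']$. Choose a set $I$ of rows that gives a square submatrix of largest absolute determinant. Let $V$ be $V_0$ times the inverse of this submatrix. The rows of $V$ in $I$ form the identity matrix, and by Cramer's rule all entries of $V$ lie in $[-1,1]$. In each block, $I$ has as many indices as there are chosen eigenvectors. So $\dim\Sy_I=d(Y,\theta')$.

Each column $\xi$ of $V$ satisfies $\norm{Y\xi}\le\theta'\sqrt m$, and hence $\norm{Y^0\xi}\le2r\sqrt m$. The entries of $\xi$ outside $J$ are therefore at most $2\sqrt m/\kappa<1$ in absolute value. It follows that $I\subseteq J$ and $d(Y,\theta')\le d$.

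\emph{Step 2: classes of witnesses.}
Cut $[-r,r]$ into at most $4\kappa$ intervals of length at most $\theta'$. Classify the witnesses with $d(Y,\theta')\ge j$, for all values of $v$, by two pieces of data: the set $I$, and the intervals containing the entries of $Y-Y^0$ in $(J\times J)\setminus(I\times I)$. There are at most $d-j$ independent such entries. So there are at most $2^d(4\kappa)^{d-j}$ classes.

Let $w,w'$ be in the same class, with matrices $V,V'$ from Step 1, and let $H=Y-Y'$. Then $\norm{H_J-H_I}\lesssim\theta'$, and
\[
(V')^\top HV=(V')^\top(YV)-(Y'V')^\top V=O_P(\theta').
\]
Every nonzero entry of $H^\perp:=H-H_J$ has a row or column index outside $J$. By Step 1, $(V')^\top H^\perp V=O_P(r/\kappa)=O_P(\theta')$. Since $(V')^\top H_IV$ is the $I\times I$ block of $H$, we conclude that $\norm{H_J}\lesssim\theta'$. Lemma~\ref{lem:proj}(2) now gives
\begin{equation}\label{eq:lin}
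Y_+-Y'_+=\J H^\perp+O_P(\theta'),\qquad Y_--Y'_-=\J H^\perp-H^\perp+O_P(\theta').
\end{equation}

\emph{Step 3: each class lies near a subspace of codimension $d$.}
For $\zeta=(u,\eta,B)\in\R^n\times\R^p\times\Sy_J^\perp$, define, with all derivatives taken at $w^0$,
\[
M_1\zeta:=Wu+\nabla c\,\eta+DG^*(B-\J B),\qquad M_2\zeta:=(\nabla c^\top u,\ E_u-\J B).
\]
Let $w,w'$ be witnesses for $v,v'$ in the same class, and take $\zeta=(x-x',\lambda-\lambda',H^\perp)$. Taylor's formula and \eqref{eq:lin} give
\begin{equation}\label{eq:M}
v-v'=M_1\zeta+O_P(\theta'),\qquad M_2\zeta=O_P(\theta').
\end{equation}
The adjoint of $M_2$ maps $(\eta,S)$ to $(\nabla c\,\eta+DG^*S,\,0,\,-\J S)$. Comparing entries shows that
\begin{equation}\label{eq:cmp}
\norm{Y^0_+S}\le2\norm{Y^0}\norm{\J S}+\theta\norm{S}.
\end{equation}
As $\theta$ is small, \eqref{eq:nd2} and \eqref{eq:cmp} yield $\norm{(\eta,S)}\lesssim\norm{M_2^*(\eta,S)}$. Thus $M_2$ maps onto $\R^p\times\Sy$ and has a right inverse of norm $O_P(1)$. Its kernel has dimension $n-d$. By \eqref{eq:M}, $v-v'$ is within $O_P(\theta')$ of $M_1(\ker M_2)$, a subspace of codimension at least $d$.

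Consequently, the vectors that have a witness in a given class have $d$ orthonormal coordinates confined to intervals of length $O_P(\theta')$. This event has probability at most $(P^C\theta'/s)^d$. Multiplying by the number of classes and using $\kappa\theta'=r$ proves (1).

\emph{Step 4: scalar blocks.}
Here $I=\{i:|Y_{ii}|\le\theta'\}$. Classify the witnesses by $I$ and by the signs of $Y_{ii}$ for $i\in J\setminus I$. This gives at most $3^d$ classes. Outside $J$, the signs are those of $Y^0$. For a fixed class, replace $\J$ by the projection onto the coordinates $i\notin I$ with $Y_{ii}>0$. Also replace $H^\perp$ by $H-H_I$ and $\Sy_J^\perp$ by $\Sy_I^\perp$. Then \eqref{eq:lin} and \eqref{eq:cmp} hold coordinate by coordinate, so Step 3 applies with codimension $|I|\ge j$. Using $j$ of the confined coordinates proves (2).

\emph{Step 5: conditioning.}
Let $d=0$, so that $\Phi'(w^0)=(M_1,M_2)$ and $\dim\ker M_2=n$. If the least singular value of $M_1$ on $\ker M_2$ is at least $1/\kappa$, the right inverse of $M_2$ gives $\norm{\Phi'(w^0)^{-1}}\le P^C\kappa\le\kappa^2$. Otherwise there is a unit vector $e$ with $|\inner{e,M_1\zeta}|\le\norm{\zeta}/\kappa$ on $\ker M_2$. Since $J=\emptyset$, \eqref{eq:lin} and \eqref{eq:M} hold for any witness $w$ and $w'=w^0$. Projecting $w-w^0$ onto $\ker M_2$, we obtain $|\inner{e,v-v^0}|\le r/\kappa+O_P(\theta')\lesssim\theta'$. This has probability at most $P^C\theta'/s$, which proves (3).
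\end{proof}

\section{Computing local minimizers}

\subsection{The algorithm and its complexity}

Let $C_1\le C_2$ be absolute positive integers, chosen in this order in the proof below. With $L$ as in Theorem~\ref{thm:main}, set
\begin{equation}\label{eq:par}
\begin{gathered}
\kappa=P^{C_2},\qquad\theta_i=\kappa^{-2i-2},\qquad r_i=\theta_i/\kappa,\qquad\tau_i=r_i^2P^{-2C_1},\\
\eps=\theta_L^4,\qquad a=\eps^3,\qquad T=a^{-4}.
\end{gathered}
\end{equation}
Among these constants, the algorithm uses only $a$ and $T$. Ties are broken by a fixed measurable rule.

\begin{algorithm}[htbp]
\caption{Constraint dissolving along a random path.}\label{alg}
\begin{algorithmic}[1]
\Require $f,c,G$, the point $x^\circ$, the vector $v$ and the noise level $\sigma$.
\State Draw $t^*$ uniformly from $\{T+1,\dots,2T\}$ and set $v_{t^*}=v$.
\State For $t=t^*,\dots,1$, set $v_{t-1}=e^{-1/T}v_t+\sigma\sqrt{1-e^{-2/T}}\,g'_t$ with independent $g'_t\sim\mathcal N(0,I_n)$.
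\State Set $z_0=(x^\circ,G(x^\circ)^{1/2})$.
\For{$t=1,\dots,t^*$}
\State Compute $w_t=w(z_{t-1},v_t)$ and the three candidates at $(z_{t-1},v_t)$.
\State Let $z_t$ minimize $f_{v_t}$ among these candidates and $z_0,\dots,z_{t-1}$.
\EndFor
\State Return $w_{t^*}$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm takes $O_P(T^2)$ operations, and $T=\kappa^{96(L+1)}$. This gives the bound on its cost.

\emph{Step 1: the law of the path.}
The Gaussian sequence \eqref{eq:ou} has covariance $\sigma^2e^{-|t-t'|/T}I_n$, so it is reversible. As $v\sim\mathcal N(0,\sigma^2I_n)$, the vectors $v_0,\dots,v_{t^*}$ have the law \eqref{eq:ou} conditionally on $t^*$. For the analysis, continue the path by \eqref{eq:ou}, and continue the loop along it. The whole path is then independent of $t^*$. The points $z_t=(x_t,Z_t)$ and $w_t$ are functions of $v_0,\dots,v_t$. The sequence $(z_t)$ stays in the set $\Omega$ of Section~\ref{sec:step} and follows the leader. Proposition~\ref{prop:stab} applies with $F=f$, $\psi(z)=x$ and $\Delta\le P^3$.

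The numbers $k_i=T\tau_i$, $0\le i\le L$, are positive integers with sum at most $T/2$. Define $t_0<\dots<t_{L+1}$ by $t_L=t^*$ and $t_{i+1}=t_i+k_i$. Each $t_i-1$ is uniform on $T$ consecutive nonnegative integers.

\emph{Step 2: stationarity and slow motion.}
Consider the conditions
\begin{align}
&\norm{v_{t_i}}\le P^4,&&\Gamma(t_i-1,t_i)\le a^3&&(0\le i\le L+1),\label{eq:E1}\\
&\norm{v_{t_{i+1}}-v_{t_i}}\le P^{10}\sqrt{\tau_i},&&\norm{x_{t_{i+1}-1}-x_{t_i-1}}\le P^{10}\sqrt{\tau_i}&&(0\le i\le L).\label{eq:E2}
\end{align}
By Markov's inequality, each of them fails with probability at most $P^{-4}$. For the left column, use $\Ex\norm{v_t}^2\le P^3$ and $\Ex\norm{v_{t_{i+1}}-v_{t_i}}^2\le2P^3\tau_i$. For the right column, Proposition~\ref{prop:stab} bounds the failure probabilities by $3P^3a$ and $12P^{-6}$.

Suppose \eqref{eq:E1} and \eqref{eq:E2} hold. By Proposition~\ref{prop:step}, each $w_{t_i}$ is an $\eps$-point for $v_{t_i}$. Its first component is $x_{t_i-1}$. Since $\eps\le\sqrt{\tau_i}$, Lemma~\ref{lem:mult} gives $\norm{w_{t_{i+1}}-w_{t_i}}\le P^C\sqrt{\tau_i}$, with $C$ independent of $C_1$ and $C_2$. Fix $C_1\ge C$. Then
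\begin{equation}\label{eq:close}
\norm{w_{t_{i+1}}-w_{t_i}}\le r_i\qquad(0\le i\le L).
\end{equation}

\emph{Step 3: the degenerate part disappears.}
Let $Y_t$ be the last component of $w_t$, and let $d_i=d(Y_{t_i},\theta_i)$. Under \eqref{eq:E1}, $(Y_{t_0})_+$ is within $(P+1)\eps$ of $G(\bar x)$ for some $\bar x\in\K$. Since $\theta_0+(P+1)\eps\le1/P$, Weyl's inequality in each block gives $d_0\le\bar d$.

Condition on $t^*$ and $\F_{t_i}$, and suppose that $w_{t_i}$ is an $\eps$-point for $v_{t_i}$. By \eqref{eq:cond}, $v_{t_{i+1}}$ is Gaussian with covariance $s_i^2I_n$, where $r_i/s_i\le P^{C_1+1}$. Apply Proposition~\ref{prop:decay} with $w^0=w_{t_i}$, $\theta=\theta_i$ and $\theta'=\theta_{i+1}\ge\eps$. Whenever \eqref{eq:E1} and \eqref{eq:E2} hold, \eqref{eq:close} shows that $w_{t_{i+1}}$ is a witness for $v_{t_{i+1}}$.

For $i<L$, we bound the probability that \eqref{eq:E1} and \eqref{eq:E2} hold and $d_{i+1}>d_i/b$. It is zero if $d_i=0$. Otherwise let $j=\lfloor d_i/b\rfloor+1$. For $b=2$, part (1) of the proposition gives the bound
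\[
\big(P^{C+C_1+1}\kappa^{-1/2}\big)^{d_i}.
\]
For scalar blocks and $b=\log_2P$, we have $3^{d_i}\le P^{2j}$, and part (2) gives the bound
\[
\big(P^{C+C_1+3}\kappa^{-1}\big)^{j}.
\]
Both are at most $P^{-4}$ when $C_2$ is a large enough absolute constant. Outside these events, $d_L\le\bar d/b^L<1$, so $d_L=0$. Part (3), applied with $i=L$, then gives $\norm{\Phi'(w_{t_L})^{-1}}\le\kappa^2$ outside one more event of probability at most $P^{-4}$.

We have excluded $5L+7$ events. As $L\le2\log_2P+1$, their number is at most $P^3$ and their total probability is at most $1/P$.

\emph{Step 4: the local minimizer.}
On the remaining event, the output $w=w_{t^*}$ is an $\eps$-point for $v$. All eigenvalues of its component $Y$ exceed $\theta:=\theta_L$ in absolute value, and $\norm{\Phi'(w)^{-1}}\le\beta:=\kappa^2$. By \eqref{eq:jac} and \eqref{eq:lip}, $\Phi'$ is Lipschitz on the ball of radius $\theta/2$ about $w$, with constant $P^C/\theta\le\Lambda:=\kappa/\theta$. Since $\theta\le\kappa^{-2}$,
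\[
\beta^2\Lambda\eps=\kappa^5\theta^3\le1/\kappa,\qquad 2\beta\eps=2\kappa^2\theta^4<\theta/2 .
\]
Lemma~\ref{lem:kant} provides a solution $w^*$ of \eqref{eq:kkt} within $2\beta\eps$ of $w$, and proves (3). With $S^*=Y^*_-$ we have $G(x^*)+S^*=|Y^*|\succeq\frac\theta2I_m$.

On the ball of radius $2\beta\eps$ about $w$, $\Phi'$ differs from $\Phi'(w)$ by at most $1/(2\beta)$. So its inverse has norm at most $2\beta$ there. By Proposition~\ref{prop:step}, the eigenvalues of $\Q_w$ on $\T_w$ are at least
\[
-P^Ca^{1/4}/\theta=-P^C\theta^2>-1/(2\beta).
\]
Lemma~\ref{lem:inertia} shows that SOSC holds at $w^*$ with modulus $1/(2\kappa^2)$. This proves (2), and $x^*$ is a strict local minimizer.

Finally, $f_v(x_{t^*-1})\le f_v(x_{t^*})+a^3\le f_v(x^\circ)+a^3$ and $\norm{x^*-x_{t^*-1}}\le2\kappa^{-6}$. These two bounds give the inequality in (1).
\end{proof}

The estimates at $w$ used in Step 4 can be checked from the output, so a successful run certifies its own success.

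\subsection{Particular feasible sets}

Let $q^2$ denote the left side of \eqref{eq:nd}, with $q\ge0$. For the following sets, \eqref{eq:nd} holds with a constant that is polynomial in $n$.
\begin{itemize}
\item \emph{Spheres and Stiefel manifolds.} For $c(X)=X^\top X-I$ we have $q=\norm{2X\lambda}=2\norm{\lambda}$. Here $\bar d=0$, also for products of such manifolds.
\item \emph{The ball.} For $G(x)=1-\norm{x}^2$ we have $q^2=(1+3\norm{x}^2)S^2$, and $\bar d=1$.
\item \emph{The box $[0,1]^n$.} Each coordinate contributes $(s-s')^2+x_is^2+(1-x_i)(s')^2$ to $q^2$. This is at least $(s^2+(s')^2)/6$.
\item \emph{The simplex and the set $\{X\succeq0:\tr X=1\}$.} Here $q^2=\norm{\lambda I-S}^2+\norm{SX^{1/2}}^2$. Thus $|\lambda|=\norm{\lambda X^{1/2}}\le2q$ and $\norm{S}\le(1+2\sqrt m)q$.
\item \emph{The nonnegative part of the sphere}, used for sparse PCA in \cite{XTWT}. Here $q^2=\norm{2\lambda x-s}^2+\sum_ix_is_i^2$. Thus $2|\lambda|\le q+|\inner{x,s}|\le(1+n^{1/4})q$ and $\norm{s}\le q+2|\lambda|$.
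\end{itemize}

Theorem~\ref{thm:main} gives a polynomial bound in the first two cases and a quasi-polynomial bound in the others. For quadratic programs the minimizer is computed exactly.

\begin{coro}
Let $n\ge3$ and $\sigma,\delta\in(0,1]$. Take any quadratic function with coefficients in $[-1,1]$ on $[0,1]^n$ or on the standard simplex, and add independent $\mathcal N(0,\sigma^2)$ noise to its linear coefficients. With probability at least $1-\delta$, an exact strict local minimizer of the perturbed function is found in $(n/(\sigma\delta))^{O(\log n/\log\log n)}$ operations.
\end{coro}
\begin{proof}
Apply Theorem~\ref{thm:main} with $P=\lceil(n/(\sigma\delta))^C\rceil$ and $\bar d\le n$. The mapping $\Phi$ is affine on the ball of radius $\theta/2$ in Step 4, so one Newton step reaches $w^*$.
\end{proof}

\subsection{Discrete feasible sets}

Let $\Omega$ be a finite set with a given starting point, in which each point has a list of neighbors. Let $\psi:\Omega\to\mathbb Z^n$ satisfy $\norm{\psi}\le R$, where $R\ge1$. A point is a local optimum for the weights $\omega\in\R^n$ if no neighbor has a larger value of $\inner{\omega,\psi}$. A \emph{greedy step} moves to the best among the current point and its neighbors.

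\begin{theo}\label{thm:disc}
Let $\omega=\bar\omega+v$, where $\bar\omega$ is arbitrary and $v\sim\mathcal N(0,\sigma^2I_n)$. Let $\delta\in(0,1)$ and $\bar\Delta=R(\norm{\bar\omega}+\sigma\sqrt n)$. With probability at least $1-\delta$, an exact local optimum for $\omega$ is found in at most $2\lceil(11\bar\Delta/(\sigma\delta))^2\rceil$ greedy steps.
\end{theo}
\begin{proof}
Let $T=\lceil(11\bar\Delta/(\sigma\delta))^2\rceil$, and draw $t^*$ and the path as in Algorithm~\ref{alg}. Obtain $z_t$ from $z_{t-1}$ by a greedy step for $\bar\omega+v_t$, and return $z_{t^*}$. We use Section~\ref{sec:stab} with $F=-\inner{\bar\omega,\psi}$, so that $\Delta\le\bar\Delta$. Write $t=t^*$. The gain $\Gamma(t,t+1)$ is nonnegative, and its mean is at most $3\bar\Delta/T$.

Suppose that $z_t$ has a strictly better neighbor $z'$ for $\bar\omega+v_t$. Then $\psi(z')-\psi(z_t)$ is a nonzero integer vector. If $e$ is its direction, then
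\[
\Gamma(t,t+1)\ge\max\{0,\inner{v_{t+1}-v_t,e}\}.
\]
By \eqref{eq:cond}, the conditional mean of the right side is at least $\sigma/\sqrt{2\pi T}-\norm{v_t}/T$. So the failure probability $\varrho$ satisfies
\[
\frac{\varrho\,\sigma}{\sqrt{2\pi T}}\le\frac{3\bar\Delta+\sigma\sqrt n}{T}\le\frac{4\bar\Delta}{T}.
\]
Hence $\varrho\le11\bar\Delta/(\sigma\sqrt T)\le\delta$.
\end{proof}

For max-cut on any graph with $n$ edges, mean weights in $[-1,1]$ and $\sigma\le1$, this gives $O(n^2/(\sigma\delta)^2)$ greedy steps. For comparison, the FLIP method has a smoothed polynomial bound on complete graphs \cite{ABPW} and quasi-polynomial bounds on general graphs \cite{ER,CGVYZ}. Our algorithm varies the weights during the search, so Theorem~\ref{thm:disc} does not bound FLIP itself.

\begin{rmk}
Both algorithms use the decomposition of the input into an unperturbed instance and $v$. This can be avoided. Suppose only $f_v$ and $\sigma$ are known. Draw $\hat v\sim\mathcal N(0,h^2\sigma^2I_n)$ with $0<h\le1$, and run the algorithm with base function $f_{v-\hat v}$, perturbation $\hat v$ and noise level $h\sigma$. The problem solved is still \eqref{NCP}. The Kullback--Leibler divergence of the law of $(v-\hat v,\hat v)$ from that of $(v,\hat v)$ is $nh^2/2$. By Pinsker's inequality, their total variation distance is at most $h\sqrt n/2$. Under the second law, the theorems apply conditionally on the first component, whose norm is at most $\sigma\sqrt{n/\delta}$ with probability at least $1-\delta$. Taking $h=\delta/\sqrt n$ adds at most $2\delta$ to the failure probability, and changes $P$ and $\bar\Delta/\sigma$ only polynomially.
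\end{rmk}

\section{Conclusion}

The local theory of constraint dissolving and other exact penalty methods starts near a point that satisfies strict complementarity and SOSC. We have shown that, under nondegeneracy and a small random linear perturbation, such a point can be reached from any feasible start at a cost that does not depend on the final accuracy. This cost is polynomial when few inequalities are nearly active together, and quasi-polynomial for general nonlinear and semidefinite constraints.

Three questions remain open. The first is whether the factor $L+1$ in the exponent is necessary. The second is whether a random perturbation of the constraints can replace the uniform bound \eqref{eq:nd}. The third is whether a comparable result holds for an arbitrary closed convex set that is known only through its projection.

\begin{thebibliography}{99}\small
\bibitem{AZ} A. A. Ahmadi and J. Zhang. On the complexity of finding a local minimizer of a quadratic function over a polytope. \emph{Math. Program.} 195, 2022.
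\bibitem{ABPW} O. Angel, S. Bubeck, Y. Peres and F. Wei. Local max-cut in smoothed polynomial time. \emph{STOC}, 2017.
\bibitem{BV} R. Beier and B. V\"ocking. Typical properties of winners and losers in discrete optimization. \emph{SIAM J. Comput.} 35, 2006.
\bibitem{BS} J. F. Bonnans and A. Shapiro. \emph{Perturbation Analysis of Optimization Problems}. Springer, 2000.
\bibitem{BC} P. B\"urgisser and F. Cucker. On a problem posed by Steve Smale. \emph{Ann. of Math.} 174, 2011.
\bibitem{CGVYZ} X. Chen, C. Guo, E. V. Vlatakis-Gkaragkounis, M. Yannakakis and X. Zhang. Smoothed complexity of local max-cut and binary max-CSP. \emph{STOC}, 2020.
\bibitem{CM} D. Cifuentes and A. Moitra. Polynomial time guarantees for the Burer--Monteiro method. \emph{NeurIPS}, 2022.
\bibitem{CGR} F. E. Curtis, L. Guo and D. P. Robinson. A local-linearly convergent algorithm for nonconvex equality-constrained optimization. arXiv:2608.12665.
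\bibitem{DD} D. Davis and D. Drusvyatskiy. Proximal methods avoid active strict saddles of weakly convex functions. \emph{Found. Comput. Math.} 22, 2022.
\bibitem{DLN} L. Devroye, G. Lugosi and G. Neu. Prediction by random-walk perturbation. \emph{COLT}, 2013.
\bibitem{DW} L. Ding and S. J. Wright. On squared-variable formulations for nonlinear semidefinite programming. Preprint, 2025.
\bibitem{DIL} D. Drusvyatskiy, A. D. Ioffe and A. S. Lewis. Generic minimizing behavior in semialgebraic optimization. \emph{SIAM J. Optim.} 26, 2016.
\bibitem{ER} M. Etscheid and H. R\"oglin. Smoothed analysis of local search for the maximum-cut problem. \emph{ACM Trans. Algorithms} 13, 2017.
\bibitem{FGHS} J. Fearnley, P. W. Goldberg, A. Hollender and R. Savani. The complexity of computing KKT solutions of quadratic programs. \emph{STOC}, 2024.
\bibitem{GEB} F. Goyens, A. Eftekhari and N. Boumal. Computing second-order points under equality constraints: revisiting Fletcher's augmented Lagrangian. \emph{J. Optim. Theory Appl.} 201, 2024.
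\bibitem{GG} F. Goyens and G. N. Grapiglia. Complexity of quadratic penalty methods with adaptive accuracy under a PL condition for the constraints. arXiv:2601.02134.
\bibitem{HL} C. He and Z. Lu. A Newton-CG based barrier method for finding a second-order stationary point of nonconvex conic optimization with complexity guarantees. \emph{SIAM J. Optim.} 33, 2023.
\bibitem{HZ} A. Hollender and M. Zampetakis. The computational complexity of finding stationary points in non-convex optimization. \emph{COLT}, 2023.
\bibitem{HLTX} X. Hu, X. Liu, K.-C. Toh and N. Xiao. Partial envelope for optimization problem with nonconvex constraints. arXiv:2510.22223.
\bibitem{JLSS} X. Jia, L. Lerch, S. Streif and M. Schaller. A constraint dissolving inexact penalty method for optimization problems with geometric constraints. arXiv:2608.24542.
\bibitem{KV} A. Kalai and S. Vempala. Efficient algorithms for online decision problems. \emph{J. Comput. System Sci.} 71, 2005.
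\bibitem{KN} J. A. Kelner and E. Nikolova. On the hardness and smoothed complexity of quasi-concave minimization. \emph{FOCS}, 2007.
\bibitem{Koj} M. Kojima. Strongly stable stationary solutions in nonlinear programs. In \emph{Analysis and Computation of Fixed Points}, Academic Press, 1980.
\bibitem{LFF} B. F. Louren\c{c}o, E. H. Fukuda and M. Fukushima. Optimality conditions for nonlinear semidefinite programming via squared slack variables. \emph{Math. Program.} 168, 2018.
\bibitem{MK} K. G. Murty and S. N. Kabadi. Some NP-complete problems in quadratic and nonlinear programming. \emph{Math. Program.} 39, 1987.
\bibitem{OR} J. M. Ortega and W. C. Rheinboldt. \emph{Iterative Solution of Nonlinear Equations in Several Variables}. Academic Press, 1970.
\bibitem{Sha} A. Shapiro. First and second order analysis of nonlinear semidefinite programs. \emph{Math. Program.} 77, 1997.
\bibitem{ST} D. A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time. \emph{J. ACM} 51, 2004.
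\bibitem{SR} J. E. Spingarn and R. T. Rockafellar. The generic nature of optimality conditions in nonlinear programming. \emph{Math. Oper. Res.} 4, 1979.
\bibitem{SZHLY} Y. Su, C. Zhang, P. Huang, T. Li and Y. Ye. Scalable first-order interior point trust region algorithms for linearly constrained optimization. arXiv:2604.24488.
\bibitem{XLT} N. Xiao, X. Liu and K.-C. Toh. Dissolving constraints for Riemannian optimization. \emph{Math. Oper. Res.} 49, 2024.
\bibitem{XTWT} N. Xiao, T. Tang, S. Wang and K.-C. Toh. An exact penalty approach for equality constrained optimization over a convex set. arXiv preprint, May 2025.
\bibitem{ZLLX} S. Zuo, Q. Lin, W. Liu and Y. Xu. First-order smoothed exact-penalty methods for equality-constrained regularized nonconvex optimization. arXiv:2611.19887.
\end{thebibliography}
\end{document}
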